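# Generic generators for C\*-algebras of real rank zero or stable rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a generic element is a single generator in every separable exact C\*-algebra of real rank zero, and in every simple separable exact C\*-algebra of stable rank one. No comparison hypothesis is made, and exactness is used only to know that quasitraces are traces. The same conclusion holds for all simple separable $\mathcal Z$-stable algebras, and for all simple separable unital tracial algebras with strict comparison by traces.

## 1. Introduction

The generator problem asks which separable C\*-algebras are generated by one element. Thiel [T1] introduced a stronger form: when is a *generic* element a generator, meaning that the generators form a dense $G_\delta$ set? For unital algebras this is the condition of *generator rank at most one*.

That condition forces real rank at most one [T1]. The two standard sources of real rank at most one are real rank zero and stable rank one. Thiel asked whether real rank zero suffices for generic generation. He observed that a positive answer would solve Kadison's generator problem for von Neumann algebras [T1, Remark 3.9 of the 2012 arXiv version].

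### Previous results

Kadison's problem was recently solved in [OA1]. In contrast, there is a simple unital AH algebra that is not singly generated [ELN2].

Single generation is known for unital $\mathcal Z$-stable algebras [TW]. Elliott, Li and Niu [ELN] proved it for simple unital tracial algebras with strict comparison by traces; see also [BCC, Ma]. They also proved it for unital pure algebras of stable rank one whose quasitraces are traces. Without comparison, it is known for special classes, such as simple AH algebras with diagonal maps [LNR] and certain crossed products (see [ELN, §1] and [BCC]).

Generic generation is known for the following separable algebras:

- AF algebras [T1], $\mathcal Z$-stable approximately subhomogeneous algebras [T3], and $\mathcal Z$-stable algebras of real rank zero [T2];
- simple tracially AF algebras [BCC];
- unital algebras that are pure, have both real rank zero and stable rank one, and whose quasitraces are traces [ELN, Theorem 1.5].

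All the algebras in this list have strict comparison.

### New results

Say that $A$ has **property (Q)** if every bounded 2-quasitrace on every hereditary subalgebra of $A$ is a trace. Exact algebras have (Q) by Haagerup's theorem ([Ha]; see [BK] for the nonunital case). The quasitrace hypothesis of [ELN] also implies (Q), by the proof of [ELN, Lemma 10.3].

**Theorem A.** *Let $A$ be a separable C\*-algebra of real rank zero with (Q). Then a generic element of $A$ is a generator.*

An algebra is *nowhere scattered* if it has no nonzero elementary ideal-quotient.

**Theorem B.** *Let $A$ be a separable C\*-algebra of stable rank one with (Q).*

1. *If $A$ is simple, then a generic element of $A$ is a generator.*
2. *If $A$ is unital and nowhere scattered, then $A$ is singly generated.*

**Corollary C.** *A generic element is a generator in:*

1. *every simple separable $\mathcal Z$-stable C\*-algebra;*
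2. *every simple separable purely infinite C\*-algebra;*
3. *every simple separable unital C\*-algebra with a tracial state and strict comparison by tracial states.*

Theorem A answers Thiel's question for exact algebras. It removes pureness, stable rank one and the unit from [ELN, Theorem 1.5].

Theorem B(1) applies to $C_r^*(\mathbb F_n)$ for $n\ge2$ [DHR]. It also applies to simple unital AH algebras with diagonal maps [EHT], and to crossed products of free minimal $\mathbb Z^d$-actions on compact metrizable spaces [LN]. The last two classes contain algebras without strict comparison. Theorem B(2) weakens pureness to nowhere scatteredness in [ELN, Corollary 1.3].

The rank hypotheses cannot simply be dropped, by [ELN2]. Quasitraces need not be traces [OA2], and we do not know whether (Q) can be removed from Theorems A and B.

### Method

We use the main theorem of [ELN] once, in a tracial ultraproduct, where comparison holds automatically. This approximates a finite set, up to tracially small errors, by an algebra with two generators. In [ELN] such errors are moved into a small corner by strict comparison, which is not available here. Three arguments take its place and give density.

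- **Transposition.** A tracially small $p$ satisfies $km[p]\le k[1]$ for some uncontrolled $k$. We cannot cancel $k$. But a column of $k$ elements can be read as a row, and this lets us move the factor $k$ to the other side of a bimodule (Lemma 5.1).
- **Few witnesses.** Such a relation can be realized in a subalgebra whose number of generators is independent of $k$ (Proposition 5.2).
- **Generic fullness.** In stable rank one, a recursion modelled on the Lanczos algorithm makes a given positive element generate a large ideal in the algebra it generates with a generic self-adjoint element (Lemma 3.6).

## 2. Conventions and quoted results

Subalgebras are C\*-subalgebras, and $C^*(S)$ is generated without adjoining a unit. We write $A^+$ and $\tilde A$ for the forced and the minimal unitization, and $\operatorname{Her}(a)=\overline{aAa}$. The notation $F\subset_\varepsilon C$ means that each element of $F$ has distance less than $\varepsilon$ from $C$.

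Call $D$ **locally $N$-generated** if for every finite $F\subset D$ and $\varepsilon>0$ there are $x_1,\dots,x_N\in D$ with $F\subset_\varepsilon C^*(x_1,\dots,x_N)$.

We use Cuntz subequivalence $\precsim$, the Cuntz semigroup $\mathrm{Cu}(A)$, and compact containment $\ll$. A relation holds *over* a subalgebra $B$ if it holds in matrices over $B^+$. Recall that $(x^*x-t)_+\sim(xx^*-t)_+$, and that $s_+\precsim y$ whenever $s=s^*\le y$ and $y\ge0$.

**(E1)** [ELN, Theorem 1.2]. Let $M$ be separable and unital, with $T(M)\neq\emptyset$ and a unital copy of $\mathcal Z$. Suppose that $a\precsim b$ whenever $a,b\in(M\otimes\mathcal K)_+$ and $d_\tau(a)<d_\tau(b)$ for all $\tau\in T(M)$. Then $M$ is singly generated.

**(E2)** [ELN, Lemma 10.1]. Let $p,q$ be projections in a separable unital algebra $A$ of real rank zero. The elements $z\in pAq$ with $pAq=\overline{\operatorname{span}}\,(pAp)z(qAq)$ are dense in $pAq$.

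Stable rank one passes to matrix algebras, stabilizations and hereditary subalgebras. In an algebra $A$ of stable rank one, the following hold.

**(S1)** [CEI]. If $f\precsim g$, then $f=r^*r$ for some $r$ with $rr^*\in\operatorname{Her}(g)$. Thus, if $n[e]\le[g]$, we may regard $M_n(\operatorname{Her}(e))$ as a hereditary subalgebra of $\operatorname{Her}(g)$, preserving Cuntz classes. We then identify $e$ with $e\otimes e_{11}$.

**(S2)** [R1, Proposition 2.4]. If $f\precsim g$ and $\varepsilon>0$, then $u(f-\varepsilon)_+u^*\in\operatorname{Her}(g)$ for some unitary $u\in\tilde A$.

**(S3)** ([APRT]; see [TV]). If $A$ is also nowhere scattered, $x'\ll x$ in $\mathrm{Cu}(A)$, and $n\geq1$, then there are $h$ and $l\in\mathbb N$ with $nh\le x$ and $x'\le lh$. Nowhere scatteredness passes to hereditary subalgebras.

Two facts connect Cuntz comparison with quasitraces.

**(GH)** (Goodearl–Handelman; see [OPR, Proposition 2.1]). Let $p$ be a positive element of a unital algebra $B$. Suppose that $km[p]\le k[1]$ fails for every $k\ge1$. Then there is an additive, order-preserving function $s$ on the Cuntz classes of positive matrices over $B$ with $s(1)=1$ and $s(p)\ge1/m$.

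**(BH)** [BH, §§I.2, II.2]. Let $\lambda:M_2(D)_+\to[0,\infty)$ be bounded, with $\lambda(0)=0$ and
$$[y_1]+[y_2]\ll[y_3]+[y_4]\ \Longrightarrow\ \lambda(y_1)+\lambda(y_2)\le\lambda(y_3)+\lambda(y_4).\tag{2.1}$$
Then $\tau(y)=\int_0^\infty\lambda((y-t)_+)\,dt$ defines a bounded 2-quasitrace on $D$.

Indeed, $y\mapsto\sup_{t>0}\lambda((y-t)_+)$ gives the same integrals and satisfies (2.1) with $\le$ in place of $\ll$. Up to normalization, it is therefore a lower semicontinuous subadditive rank function on $M_2(D)$. Such a function is given by a measure on each commutative subalgebra.

We also use the standard theory of real rank zero [BP], including the refinement property for equivalence classes of projections [Z1, AP].

## 3. Generic elements in stable rank one

In this section $A$ has stable rank one.

**Lemma 3.1.** *Let $g,h\in A_+$ and let $T\in A^+$ be positive. Suppose the open set*
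$$S=\{v\in A:\ T+|gvh|^2\text{ is invertible in }A^+\}$$
*is nonempty. Then $S\cap(b+\overline{gAh})$ is dense in $b+\overline{gAh}$ for every $b\in A$. In particular, $S$ is dense in $A$.*

*Proof.* For $c\in A^+$, the set of $y\in A^+$ with $1+cy$ invertible is dense. To see this, first make $y$ invertible, write $1+cy=(y^{-1}+c)y$, and then perturb $y^{-1}$.

Take $v_0\in S$ and put $w_0=gv_0h$ and $L=(T+w_0^*w_0)^{-1}$. For $v=v_0+y$,
$$LT+Lw_0^*(gvh)=1+Lw_0^*g\,y\,h .$$
This is invertible exactly when $1+(hLw_0^*g)y$ is. In that case the column $(T^{1/2},gvh)$ is left invertible, so $T+|gvh|^2$ is invertible.

Hence for every $b\in A$ there are arbitrarily small $y\in A^+$ with $T+|g(b+y)h|^2$ invertible. Replace $y$ by $g^{1/k}yh^{1/k}\in\overline{gAh}$ for large $k$. ∎

We combine this with the following observation, for $s,y\in A_+$ and $t>0$:
$$(t-s)_++y\text{ invertible}\ \Longrightarrow\ (s-t)_+\precsim y\text{ over }C^*(s,y).\tag{3.1}$$
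It follows by multiplying on both sides by $(s-t)_+$.

**Lemma 3.2.** *If $f\precsim g$ in $A$, then $f\precsim g$ over $C^*(f,g,v)$ for generic $v\in A$.*

*Proof.* For $t>0$, the element $(t-f)_++|gvf|^2$ is invertible when $v^*g^2v$ is close enough to $f$. By Lemma 3.1 and Baire's theorem, for generic $v$ it is invertible for all $t=1/j$. Apply (3.1). ∎

For a positive contraction $\rho$ and $z\in\mathrm{Cu}(A)$, write $\rho\lhd z$ if $[(\rho-t)_+]\le z$ for some $t\in[0,1)$.

**Lemma 3.3.** *Let $f\in A_+$ and $b\in A$. Let $\rho\in A_+$ be a contraction with $\rho\lhd n[f]$, where $n\ge1$. There are an arbitrarily small $v\in\overline{fA\rho}$ and an $\eta>0$ such that*
$$w=f(b+v)\rho,\qquad f'=(w^*w-\eta)_+,\qquad g=(1-\eta^{-1}w^*w)_+,\qquad \rho'=g\rho g$$
*have the following properties.*

1. *$f'$ and $\rho'$ are orthogonal elements of $\operatorname{Her}(\rho)$, and $f'\precsim f$.*
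2. *$\rho'\lhd(n-1)[f']$.*
3. *If $\rho'\lhd z$, then $\rho\lhd[f]+z$.*

*Proof.* Property (1) holds for all $v$ and $\eta$. So does (3), because
$$\rho-t\le(\rho^{1/2}g^2\rho^{1/2}-t)_++\rho^{1/2}(1-g^2)\rho^{1/2}$$
and $1-g^2\precsim w^*w\precsim f$.

For (2), choose $t<1$ and $x_1,\dots,x_n\in A$ with $\sum x_j^*f^2x_j$ close to $(\rho-t)_+$. Put $w_j=fx_j\rho$. Then $1-\rho+\sum|w_j|^2$ is close to $1-\rho+\rho^2(\rho-t)_+$, so we may assume it is invertible. For small $\theta>0$, put
$$y_j=(|w_j|^2-\theta)_+,\qquad Y=y_2+\dots+y_n .$$
Then $1-\rho+Y+|w_1|^2$ is still invertible. Each $(\theta-|w_j|^2)_++|w_j|^2$ is invertible as well.

Apply Lemma 3.1 to these $n$ conditions. It gives an arbitrarily small $v\in\overline{fA\rho}$ for which
$$1-\rho+Y+w^*w\ge c\quad\text{for some }c\in(0,1],$$
and for which $(\theta-|w_j|^2)_++w^*w$ is invertible for all $j\ge2$. Choose $\eta<c$ so small that the latter elements stay invertible when $w^*w$ is replaced by $f'$. By (3.1), $y_j\precsim f'$.

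Multiply the last displayed inequality by $g$ on both sides, and use $gw^*wg\le\eta g^2$. This gives
$$\rho'\le(1+\eta-c)g^2+gYg\le(1+\eta-c)+gYg .$$
Hence $[(\rho'-(1+\eta-c))_+]\le[Y]\le(n-1)[f']$. ∎

**Lemma 3.4.** *If $x'\ll x\le nz$ in $\mathrm{Cu}(A)$, there are $z=y_0\ge y_1\ge\dots\ge y_n$ with*
$$y_1+\dots+y_n\le x,\qquad x'\le y_0+y_1+\dots+y_n .$$

*Proof.* Work in $A\otimes\mathcal K$. Write $z=[f_0]$ and $x=[a]$, with $x'\le[(a-\varepsilon)_+]$. Put $\rho_0=\min(1,a/\varepsilon)$.

Apply Lemma 3.3 successively to get $f_j,\rho_j$ with $\rho_j\lhd(n-j)[f_j]$, and put $y_j=[f_j]$. By (1), the $y_j$ decrease and $f_1,\dots,f_n$ are mutually orthogonal in $\operatorname{Her}(a)$. Since $\rho_n\lhd0$, property (3) gives $\rho_0\lhd y_0+\dots+y_{n-1}$. Finally, $(a-\varepsilon)_+\precsim(\rho_0-t)_+$ for every $t<1$. ∎

**Lemma 3.5.** *Suppose $A$ is nowhere scattered. For $x'\ll x$ and $n\ge1$, there are $e,c\in\mathrm{Cu}(A)$ with*
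$$x'\le ne\le x+c,\qquad nc\le x.$$

*Proof.* Choose $x''$ with $x'\ll x''\ll x$. By (S3) there are $h,l$ with $n^2h\le x$ and $x''\le lh$. Lemma 3.4 gives $h=y_0\ge\dots\ge y_l$; put $y_j=0$ for $j>l$. Let $e=y_0+y_n+y_{2n}+\cdots$ and $c=nh$. Monotonicity gives
$$x'\le\sum_{j\ge0}y_j\le ne\le nh+\sum_{j\ge1}y_j\le c+x .\qquad∎$$

**Lemma 3.6.** *Let $f,\rho\in A_+$ be orthogonal, with $f$ full. Let $b=b^*\in A$ and $\varepsilon>0$. There is an arbitrarily small self-adjoint*
$$v\in\overline{\operatorname{span}}\,(fA\rho+\rho Af+\rho A\rho)$$
*such that $\operatorname{dist}(\rho,I)<\varepsilon$, where $I$ is the ideal of $C^*(f,\rho,b+v)$ generated by $f$.*

*Proof.* Replacing $\rho$ by $\min(1,\rho/\varepsilon)$, we may assume that $\rho$ is a contraction and $\varepsilon=1$. Fullness gives $\rho\lhd n[f]$ for some $n$. We keep only this consequence of fullness and induct on $n$. If $n=0$, then $\|\rho\|<1$.

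For $n\ge1$, take $v_1,w,f',g,\rho'$ from Lemma 3.3, and put $b_1=b+v_1+v_1^*$. The inductive hypothesis for $f',\rho',b_1$ gives a small self-adjoint $v_2\in\operatorname{Her}(\rho)$. Put $v=v_1+v_1^*+v_2$.

Since $fv_1^*=fv_2=0$, we have $w=f(b+v)\rho\in I$. Hence $f'$, $1-g$ and $\rho-\rho'$ lie in $I$. So $I$ contains the ideal of $C^*(f',\rho',b+v)$ generated by $f'$. Therefore $\operatorname{dist}(\rho,I)=\operatorname{dist}(\rho',I)<1$. ∎

## 4. Approximation in trace

For $x\in D$, let $\|x\|_2=\sup_\tau\tau(x^*x)^{1/2}$, where $\tau$ runs over the positive traces on $D$ of norm at most one.

An **$n$-frame** in a unital algebra is a family of partial isometries $s_1,\dots,s_{2n}$, generating a finite-dimensional algebra, such that $e:=s_1$ is a projection and
$$\sum_js_js_j^*=1,\qquad e=s_1^*s_1=\dots=s_n^*s_n\ge s_{n+1}^*s_{n+1}\ge\dots\ge s_{2n}^*s_{2n}.$$

A separable unital algebra of real rank zero with no nonzero representation of dimension less than $n$ has an $n$-frame. Indeed, it contains a unital finite-dimensional subalgebra whose summands have size at least $n$ [PR, Proposition 5.7]. Subdivide these so that their sizes lie in $[n,2n)$. Then let $s_j$ be the sum of the matrix units $e_{j1}$ of the summands of size at least $j$.

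**Lemma 4.1.** *Let $D$ be separable and unital, of real rank zero. Let $I_n$ be the intersection of the kernels of its irreducible representations of dimension less than $n$, and let $\varepsilon>0$.*

1. *If $p$ is a projection and $F\subset pDp$ is finite, then $F\subset_\varepsilon E+p'Dp'$ for some finite-dimensional subalgebra $E$ and some projection $p'\in pI_np$.*
2. *Let $E\subset D$ be a finite-dimensional subalgebra and $p'\in I_n$ a projection. The ideal $J$ generated by $p'$ has an approximate unit of projections $q$ that commute with $E$ and for which $qDq$ has an $n$-frame.*
3. *If $F\subset D$ is finite, then $F\subset_\varepsilon E\oplus qDq$, where $qDq$ has an $n$-frame and $E\subset(1-q)D(1-q)$ is finite-dimensional.*

*We allow $q=0$.*

*Proof.* (1) The algebra $pDp/pI_np$ is subhomogeneous of real rank zero, hence AF [BE]. Its finite-dimensional subalgebras lift, because $pDp$ has real rank zero. The ideal $pI_np$ has an approximate unit of projections.

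(2) We may assume $1\in E$. For each summand of $E$, take an increasing approximate unit of projections in $e_{11}Je_{11}$, and copy it along the diagonal with the matrix units. Summing gives an increasing approximate unit $(q_j)$ of $J$ that commutes with $E$.

Every irreducible representation of $J$ has dimension at least $n$. So the increasing open sets $\{\pi\in\hat J:\operatorname{rank}\pi(q_j)\ge n\}$ cover $\hat J$. This space is compact, since $J$ is generated by a projection. Thus, for large $j$, the algebra $q_jDq_j$ has no nonzero representation of dimension less than $n$.

(3) Combine (1) and (2), and replace $E$ by $(1-q)E$. ∎

**Lemma 4.2.** *Let $D$ be separable and unital, of real rank zero. Let $P,Q$ be projections with $\tau(P)\le\tau(Q)$ for all $\tau\in T(D)$. For every $\varepsilon>0$ there is a projection $P'\le P$ with $P'\precsim Q$ and $\|P-P'\|_2<\varepsilon$.*

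*Proof.* We use an exhaustion like that in the proof of (E2). Let $(x_i)$ list a countable dense subset of $D$, with each element repeated infinitely often. Put $P_0=P$ and $Q_0=Q$.

At step $i$, let $y=Q_{i-1}x_iP_{i-1}$, and choose a projection $r\in\operatorname{Her}(y^*y)$ with $\|y-yr\|<1/i$. Then $r\le P_{i-1}$, and $r\sim r'$ for some projection $r'\le Q_{i-1}$. Put $P_i=P_{i-1}-r$ and $Q_i=Q_{i-1}-r'$. Then $\|Q_ix_iP_i\|<1/i$, and $\tau(P_i)\le\tau(Q_i)$ for all $\tau$.

Fix $\tau$, and let $P_\infty,Q_\infty$ be the decreasing limits in $\pi_\tau(D)''$. Then $Q_\infty\pi_\tau(D)P_\infty=0$, so the central support $z$ of $P_\infty$ annihilates $Q_\infty$. Since $\tau(z\,\cdot)$ is a trace on $D$,
$$\tau(P_\infty)=\lim_i\tau(zP_i)\le\lim_i\tau(zQ_i)=0.$$
By Dini's theorem, $\tau(P_i)\to0$ uniformly in $\tau$. Take $P'=P-P_i$ for large $i$. ∎

**Proposition 4.3.** *Suppose that $D$ has real rank zero, or is nowhere scattered of stable rank one. For every finite $F\subset D$ and $\delta>0$, there is a subalgebra with two generators that contains $F$ up to $\delta$ in $\|\cdot\|_2$.*

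*Proof.* **Real rank zero.** Passing to a subalgebra can only increase $\|\cdot\|_2$. So we may assume that $D$ is separable and, after approximating $F$ in a corner, unital.

By Lemma 4.1(3), $F\subset_{1/n}E_n\oplus D_n$, where $D_n=q_nDq_n$ has an $n$-frame. Each $E_n$ is singly generated. It therefore suffices, for arbitrarily large $n$, to approximate $q_nFq_n$ in $\|\cdot\|_2$ by a singly generated subalgebra of $D_n$. This is trivial when $D_n$ has no tracial state, so assume that each $D_n$ has one.

For a free ultrafilter $\omega$, let
$$M=\prod_nD_n\Big/\{(x_n):\lim_\omega\|x_n\|_2=0\},$$
where the seminorms are computed in the $D_n$. Then $M$ has real rank zero and has tracial states.

If $j_n\to\infty$ and $2^{j_n}/n\to0$, the frames give copies of $M_{2^{j_n}}$ in $D_n$ whose units have trace at least $1-2^{j_n}/n$. So $M$ contains $M_{2^\infty}$, and hence $\mathcal Z$, unitally.

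Let $P,Q$ be projections in a matrix algebra over $M$ with $\tau(P)<\tau(Q)$ for all $\tau\in T(M)$. Lift them to sequences of projections $(P_n)$ and $(Q_n)$. For $\omega$-almost all $n$ we have $\tau(P_n)\le\tau(Q_n)$ on $T(D_n)$, since otherwise a limit trace gives a contradiction. By Lemma 4.2, $P\precsim Q$.

A countable closing-off argument gives a separable unital subalgebra $M_0\subset M$ of real rank zero such that:

- $M_0$ contains the copy of $\mathcal Z$ and the classes of $(q_nzq_n)_n$ for $z\in F$;
- projections in matrices over $M_0$ that are subequivalent over $M$ are subequivalent over $M_0$.

Suppose $a,b\in(M_0\otimes\mathcal K)_+$ satisfy $d_\tau(a)<d_\tau(b)$ on $T(M_0)$. Let $(Q_i)$ be an increasing approximate unit of projections for $\operatorname{Her}(b)$. For each projection $P\in\operatorname{Her}(a)$, compactness gives an $i$ with $\tau(P)<\tau(Q_i)$ on $T(M_0)$, and hence on $T(M)$. So $P\precsim Q_i$, and therefore $a\precsim b$.

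By (E1), $M_0=C^*(g)$ for some $g$. Lift $g$ to $(g_n)$, and approximate the finitely many classes $(q_nzq_n)_n$ by $*$-polynomials in $g$. Then $C^*(g_n)$ is the required subalgebra for $\omega$-almost all $n$.

**Stable rank one.** Let $M=\ell^\infty(D)/\{(x_n):\lim_\omega\|x_n\|_2=0\}$. It suffices to show that $M$ has real rank zero. We can then apply the first case to the image of $F$ in $M$ and lift the two generators, since limit traces are traces on $M$. For simple $D$, real rank zero of $M$ is due to Fu [Fu]. We give a proof in our setting.

*Claim.* For $a\in D_+$, $\varepsilon>0$ and $n\ge1$, there is a positive contraction $P\in\operatorname{Her}(a)$ with $P(a-\varepsilon)_+=(a-\varepsilon)_+$ and $\|P-P^2\|_2^2\le3/n$.

By Lemma 3.5 and (S1), there are positive elements $e$ and $c$, with $c\in D$, such that
$$[(a-\varepsilon/3)_+]\le n[e]\le[a]+[c],\qquad n[c]\le[a].$$
Thus $d_\tau(e)\le2/n$ and $d_\tau(c)\le1/n$ whenever $\|\tau\|\le1$.

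Embed $M_n(\operatorname{Her}(e))$ in $\operatorname{Her}(a\oplus c)\subset M_2(D)$. For some $\eta>0$ we have $(a-2\varepsilon/3)_+\precsim(e-\eta)_+\otimes1_n$. By (S2), applied in $\operatorname{Her}(a\oplus c)$, we may conjugate the embedding so that
$$(a-\varepsilon)_+\oplus0\in\operatorname{Her}((e-\eta)_+\otimes1_n).$$

Let $\varphi_j$ be $0$ on $[0,(j-1)\eta/n]$, be $1$ on $[j\eta/n,\infty)$, and be linear in between. Put $R=\operatorname{diag}(\varphi_1(e),\dots,\varphi_n(e))$. Then $R$ acts as a unit on $(a-\varepsilon)_+\oplus0$. The functions $\varphi_j-\varphi_j^2$ are mutually orthogonal, so $R-R^2\precsim e$.

View $R$ in $M_2(D)$ and put $P=R_{11}$. Then $P-P^2=(R-R^2)_{11}+R_{12}R_{21}$, which has trace at most $d_\tau(e)+d_\tau(c)\le3/n$. This proves the claim.

Given $a=(a_n)\in M_+$, apply the claim to each $(a_n-\varepsilon)_+$. We obtain a projection $P\in M$ with $\min(1,a/\varepsilon)P=P$ and $\|a-Pa\|\le2\varepsilon$. In particular $P\in\operatorname{Her}(a)$. So $M$ has real rank zero [BP]. ∎

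## 5. Storing tracially small elements without comparison

**Lemma 5.1 (Transposition).** *Let $B\subset D$ be any C\*-algebras. Let $p\in B_+$, and let $e$ be a positive matrix over $B$. Suppose that, over $B$,*
$$[p]\le K[e],\qquad Km[p]\le L[1],\qquad L[e]\le c[1]$$
*for positive integers $K,L,m,c$. Then for any $m$ elements $z_i\in\operatorname{Her}_D(p)$ and $\varepsilon>0$, there are $x_1,\dots,x_c\in D$ with $\{z_i\}\subset_\varepsilon C^*(B,x_1,\dots,x_c)$.*

*Proof.* For positive $f\in M_r(B^+)$ and $g\in M_s(B^+)$, let $\langle f,g\rangle=\overline{fM_{r,s}(D)g}$. Write $\langle f,g\rangle\to\langle f',g'\rangle$ if the following holds: for every $y\in\langle f,g\rangle$ and $\varepsilon>0$, there is $y'\in\langle f',g'\rangle$ such that the entries of $y$ lie within $\varepsilon$ of the algebra generated by $B$ and the entries of $y'$. This relation is transitive, by continuity of polynomials.

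It holds when $f\precsim f'$ and $g\precsim g'$ over $B$. Indeed, if $f\approx af'a^*$ and $g\approx bg'b^*$ for matrices $a,b$ over $B^+$, then
$$fyg\approx a\,(f'a^*ybg')\,b^*.$$

Write $kf$ for the direct sum of $k$ copies of $f$. Both $\langle kf,g\rangle$ and $\langle f,kg\rangle$ consist of $k$-tuples from $\langle f,g\rangle$, arranged as a column or as a row. So the relation holds between them in both directions. Consequently
$$\langle mp,p\rangle\to\langle mp,Ke\rangle\to\langle Kmp,e\rangle\to\langle L1,e\rangle\to\langle1,Le\rangle\to\langle1,c1\rangle=D^c.\qquad∎$$

The next proposition is the only place where (Q) is used.

**Proposition 5.2.** *Let $D$ be separable with (Q). Suppose it is unital of real rank zero, or nowhere scattered of stable rank one. Let $p\in D_+$, and let $\bar p\in D_+$ be a contraction with $\bar pp=p$. Suppose $\tau(\bar p)<1/m$ for every trace of norm at most one. Then any $m$ elements of $\operatorname{Her}(p)$ lie arbitrarily close to a subalgebra with at most $300$ generators.*

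*Proof for real rank zero.* The algebra $\operatorname{Her}(p)$ has an approximate unit of projections, all below $\bar p$. So we may assume that $p$ is a projection. By (GH), (BH) and (Q), there is $k$ with $km[p]\le k[1_D]$. Put $n=4km$.

By Lemma 4.1(1), at the cost of one generator for $E$, we may replace $p$ by a smaller projection lying in $I_n$. Apply Lemma 4.1(2) with $E=\mathbb Cp$. A sufficiently late $q$ satisfies $q\ge p$. It also satisfies $km[p]\le k[q]$, since $p\otimes1_{km}$ is equivalent to a projection in $M_k(J)$. Replacing $D$ by $qDq$, we may assume that $D$ has an $n$-frame $(s_j)$, with $e=s_1$.

We use the following observation. Any finite family of partial isometries $v_i$ with orthogonal initial projections lies in the algebra generated by the two elements $\sum_i v_i$ and $\sum_i i\,v_i^*v_i$.

Since $[p]\le2n[e]$, refinement gives partial isometries $v_1,\dots,v_{2n}$ with $\sum v_i^*v_i=p$ and $v_iv_i^*\le e$. Let $(p_\sigma)$ be the list of $2kmn$ projections consisting of $km$ copies of each $v_iv_i^*$. Then
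$$\sum_\sigma[p_\sigma]=km[p]\le2kn[e].$$
Refinement gives partial isometries $v_{\sigma t}\in eDe$, for $1\le t\le2kn$, with
$$\sum_tv_{\sigma t}^*v_{\sigma t}=p_\sigma,\qquad\sum_\sigma v_{\sigma t}v_{\sigma t}^*\le e .$$

Apply the observation for each $\sigma$. All the $v_{\sigma t}$ lie in an algebra generated by $4kmn=n^2$ elements of $eDe$, which we label $x_{ij}$ for $i,j\le n$. Put $X=\sum s_ix_{ij}s_j^*$, so that $x_{ij}=s_i^*Xs_j$.

The frame, the $v_i$ and $X$ lie in an algebra $B$ with four generators. Over $B$ we have
$$[p]\le2n[e],\qquad km[p]\le2kn[e],\qquad n[e]\le[1].$$
Since $k$ divides $2n$, Lemma 5.1 applies with $K=2n$, $L=4n$ and $c=4$. In total, nine generators suffice. ∎

*Proof for stable rank one.* Fix a strictly positive $d\in D$. We first find a subalgebra $B\ni p$ with $290$ generators, and a $k$, such that
$$km[p]\le k[1]\quad\text{over }B.\tag{5.1}$$

**Step 1: candidates for $B$.** Let $i=(\mathcal F,\varepsilon)$, where $\mathcal F\subset M_2(D)_+$ is finite and $\varepsilon>0$. Choose $n\ge\max(2,|\mathcal F|,1/\varepsilon)$. Lemma 3.5, with $x=2[d]$, gives a positive element $e$ such that
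$$[(y-\varepsilon/2)_+]\le n[e]\le4[d]\qquad(y\in\mathcal F).$$
Regard $M_n(\operatorname{Her}(e))$ as a hereditary subalgebra of $M_4(D)$. By Lemma 3.4 and (S1), for each $y\in\mathcal F$ there is a positive *diagonal* matrix $\hat y\in M_n(\operatorname{Her}(e))$ with
$$\hat y\precsim y,\qquad(y-\varepsilon)_+\precsim\hat y\oplus e.\tag{5.2}$$

These matrices have at most $n^2$ diagonal entries in total. Place all of them in one matrix $X\in M_n(\operatorname{Her}(e))$. The shift $S=\sum_{j<n}e\otimes e_{j,j+1}$ generates $M_n(C^*(e))$. Since $e$ is strictly positive in $\operatorname{Her}(e)$, the algebra $C^*(S,X)$ contains every $\hat y$.

Consider the finitely many direct sums of four elements taken from $\{0,p,d,e\}\cup\{\hat y:y\in\mathcal F\}$. They lie in $M_{16}(D)$. By Lemma 3.2, a single $v\in M_{16}(D)$ witnesses all the subequivalences between them that hold over $D$.

Let $B_i$ be generated by $p$, $d$ and the entries in $D$ of $S$, $X$ and $v$. It has $2+32+256=290$ generators, and all those subequivalences hold over $B_i$. Also $n[e]\le4[1]$ over $B_i$.

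**Step 2: some $B_i$ satisfies (5.1).** Suppose not. Then (GH), applied to $B_i^+$, gives functions $s_i$ with $s_i(1)=1$ and $s_i(p)\ge1/m$. Note that $s_i(e)\le4\varepsilon$.

Take a cofinal ultrafilter $\omega$ on the directed set of indices $i$, and put
$$\lambda(y)=\lim_\omega s_i(\hat y)\in[0,4]\qquad(y\in M_2(D)_+).$$
Suppose $[y_1]+[y_2]\ll[y_3]+[y_4]$. For all large $i$, (5.2) gives
$$\hat y_1\oplus\hat y_2\precsim\hat y_3\oplus\hat y_4\oplus e\oplus e$$
over $D$, and hence over $B_i$. So $\lambda$ satisfies (2.1).

For $y\in D_+$ we have $\hat y\precsim d$, so $\lambda(y)\le1$. By (BH) and (Q), $\tau(y)=\int_0^\infty\lambda((y-t)_+)\,dt$ is a trace on $D$ of norm at most one.

Now let $0\le t<1$ and $y=(\bar p-t)_+$. If $y\in\mathcal F$ and $\varepsilon<1-t$, then $p\precsim(y-\varepsilon)_+\precsim\hat y\oplus e$. Hence $\lambda(y)\ge1/m$. Integrating over $t$ gives $\tau(\bar p)\ge1/m$, a contradiction. This proves (5.1), and we may assume $k\ge2$.

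**Step 3: transposition.** Since $[p]\ll[d]$, Lemma 3.5 gives a new $e$ with $[p]\le k[e]\le2[d]$. Embed $M_k(\operatorname{Her}(e))$ in $M_2(D)$. By (S1), choose $r\in M_2(D)$ with $r^*r=p\oplus0$ and $rr^*\in M_k(\operatorname{Her}(e))$.

Adjoin to $B$ the eight entries in $D$ of $r$ and of the shift in $M_k(\operatorname{Her}(e))$. Over the enlarged algebra, $[p]\le k[e]\le2[1]$. Lemma 5.1 applies with $K=L=k$ and $c=2$. The total is $290+8+2=300$ generators. ∎

**Theorem 5.3.** *Let $D$ be separable with (Q). Suppose it has real rank zero, or is nowhere scattered of stable rank one. Then $D$ is locally $302$-generated.*

*Proof.* In the real rank zero case, pass to a unital corner. Let $z_1,\dots,z_m$ be self-adjoint, let $\varepsilon>0$, and choose $\delta<\varepsilon/m$. Proposition 4.3 gives self-adjoint elements $c_i$ in a subalgebra with two generators such that $\|z_i-c_i\|_2<\delta$. Put
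$$y=\sum_i(z_i-c_i)^2,\qquad p=(y-\varepsilon^2)_+,\qquad\bar p=\min(1,y/\varepsilon^2).$$
Then $\bar pp=p$, and $\tau(\bar p)\le m\delta^2/\varepsilon^2<1/m$ whenever $\|\tau\|\le1$.

Let $0\le\varphi\le1$ be continuous, equal to $0$ on $[0,\varepsilon^2]$ and to $1$ on $[4\varepsilon^2,\infty)$. Since $(z_i-c_i)^2\le y$, the element $z_i-c_i$ is within $4\varepsilon$ of $\varphi(y)(z_i-c_i)\varphi(y)\in\operatorname{Her}(p)$. Apply Proposition 5.2. ∎

## 6. Proof of Theorem A

**Every unital corner $D$ of $A$ is locally $1$-generated.** We use a matrix encoding in the style of Olsen and Zame [OZ]. Put $n=604$. By Lemma 4.1(3), it suffices to treat a finite subset of $E\oplus qDq$, where $qDq$ has an $n$-frame $(s_j)$ with $e=s_1$.

Every $z\in qDq$ equals $\sum_{i,j}s_i(s_i^*zs_j)s_j^*$, and $s_i^*zs_j\in eDe$. By Theorem 5.3, any finite number of these coefficients lie arbitrarily close to an algebra generated by self-adjoint elements $x_1,\dots,x_n\in eDe$. Put
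$$\alpha=\sum_{j\le2n}j\,s_js_j^*,\qquad\beta=\sum_{j\le n}s_jx_js_j^*+\sum_{j<2n}(s_{j+1}s_j^*+s_js_{j+1}^*).$$
Cutting $\beta$ by the spectral projections of $\alpha$ recovers all the $s_j$, and then all the $x_j$.

Write $E=C^*(\alpha_0,\beta_0)$ with $\alpha_0,\beta_0$ self-adjoint and $\alpha_0$ negative and invertible in $E$. Then $C^*(\alpha+\alpha_0,\beta+\beta_0)$ contains $q$, so it contains both $E$ and $C^*(\alpha,\beta)$. This proves the assertion.

**Density.** We localize the argument of [ELN, Proposition 10.2]. Let $a,b\in A$ be self-adjoint, $z\in A$ and $\varepsilon>0$. By Baire's theorem, it suffices to find a self-adjoint pair $(a',b')$ arbitrarily near $(a,b)$ with $\operatorname{dist}(z,C^*(a',b'))<\varepsilon$. Approximating in a corner, we may assume that $A$ is unital.

Approximate $a$ by an element with finite spectrum. Then do the same for the compressions of $b$ to its spectral projections. After a small perturbation, there is a partition of unity by projections $q_l$ such that
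$$a=\sum_l\lambda_lq_l,\qquad q_lbq_l=\mu_lq_l,$$
where the $\lambda_l$ are distinct and nonzero. By (E2), perturb the off-diagonal blocks of $b$ so that $b$ and the corners $q_lAq_l$ generate $A$.

By the first part of the proof, there are self-adjoint $\alpha_l,\beta_l\in q_lAq_l$ such that $z$ is within $\varepsilon$ of the algebra generated by $b$ and all the $\alpha_l,\beta_l$. For small $\delta>0$, put
$$a'=a+\delta\sum_l\alpha_l,\qquad b'=b+\delta\sum_l\beta_l .$$
Functional calculus of $a'$ recovers each $q_l$, and hence each $\alpha_l$. Next, $q_lb'q_l=\mu_lq_l+\delta\beta_l$ recovers each $\beta_l$, and hence $b$. So $\operatorname{dist}(z,C^*(a',b'))<\varepsilon$. ∎

## 7. Proofs of Theorem B and Corollary C

Elementary algebras are covered by Theorem A, and simple nonelementary algebras are nowhere scattered. So Theorem B follows from Theorem 5.3 and the next result.

**Theorem 7.1.** *Let $A$ be separable and nowhere scattered, of stable rank one. Suppose there is $N$ such that every hereditary subalgebra of $A$ is locally $N$-generated. If $A$ is unital, it is singly generated. If $A$ is simple, a generic element is a generator.*

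Assume from now on that $A$ is unital or simple, and let $1$ denote the unit of $\tilde A$. Call a self-adjoint pair $(a,b)$ in $A$ **flat** if there are real numbers $\lambda\ne0$ and $\mu$, a full $h\in A_+$, and $t\in A_+$, such that
$$a\le\lambda,\qquad ah=\lambda h,\qquad h(b-\mu)h=0,$$
and $t$ acts as the identity on $\ker a$ in every nondegenerate representation. If $A$ is unital, we can always take $t=1$, and the pair $(1,0)$ is flat.

**Lemma 7.2.** *If $A$ is simple, flat pairs are dense.*

*Proof.* Suppose first that $A$ is nonunital, with strictly positive element $d$. After a small perturbation of $a$, we have $ta=a$ for $t=\min(1,d/\eta)$ and some $\eta>0$. Replace $a$ by $a+\varepsilon t$. Now $(1-t)a=\varepsilon t(1-t)$. Since $t$ is injective in nondegenerate representations, it acts as the identity on $\ker a$. Also $\max\sigma(a)>0$, because $\sigma(t)$ meets $(0,1)$.

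Whether or not $A$ is unital, choose $\lambda\neq0$ slightly below $\max\sigma(a)$, with $\lambda>0$ in the nonunital case. Let $H=\operatorname{Her}((a-\lambda)_+)\ne0$, and replace $a$ by $\min(a,\lambda)$. Then $a\le\lambda$ and $(a-\lambda)H=0$. The condition on $t$ persists.

Choose a pure state $\phi$ of $A$ and a positive contraction $k_0\in H$ with $\phi(k_0)=1$. Put $\mu=\phi(b)$. Excision of $\phi$ [AAP, Proposition 2.2], applied to $k_0(b-\mu)k_0$, gives a positive $k\in H$ of norm one with $\|k(b-\mu)k\|$ arbitrarily small.

After a small change of $k$ by functional calculus, there is a nonzero $h\in H_+$ with $kh=h$. Replace $b$ by $b-k(b-\mu)k$. The resulting pair is flat. ∎

**Lemma 7.3.** *Let $(a,b)$ be flat, $z\in A$ and $\varepsilon>0$. There is a flat pair $(a',b')$ arbitrarily near $(a,b)$ with $\operatorname{dist}(z,C^*(1,a',b'))<\varepsilon$.*

*Proof.* **Step 1: spectral labels.** Put $n=2N+1$. By (S3) and (S1), $\operatorname{Her}(h)$ contains a hereditary subalgebra $M_{2n}(\operatorname{Her}(d))$ with $d$ full in $A$. Rescale $d$ so that $c=(d-1)_+$ is still full. Both choices use that $A$ is simple or unital. Put $g=\min(1,d)$, so that $gc=c$.

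With $\lambda_j=n+2-j$, define
$$\alpha=\sum_{j=1}^n\lambda_j\,g\otimes e_{jj},\qquad u=\sum_{j=1}^n\lambda_j\,g\otimes e_{n+j,j},\qquad f=c\otimes e_{11}.$$
Then $u^*u=\alpha^2$, $u^*\alpha=0$ and $\|u\|\le n+1$. For small $\delta>0$ with $\delta(n+1)<|\lambda|$, put
$$a'=a+\delta\alpha,\qquad b_1=b+\delta(u+u^*).$$

Since $a\le\lambda$ and $a\alpha=\lambda\alpha$, we have $(a'-\lambda)_+=\delta\alpha$. Hence $\alpha\in C^*(1,a')$. Moreover $\ker a'=\ker a\subset\ker\alpha$ in every nondegenerate representation.

Let $H_0=\operatorname{Her}((\alpha-1)_+)$, which contains $f$. The closed affine space
$$\mathcal B=\{x=x^*\in A:\ H_0(x-\mu)H_0=0\}$$
contains $b_1$.

**Step 2: a generic perturbation.** The positive elements
$$\rho_1=(1-\alpha)_+\,(a')^2,\qquad\rho_2=(1-\alpha)_+\,t\,(1-\alpha)_+$$
are orthogonal to $H_0$. So the perturbations that Lemma 3.6 provides for $f$ and $\rho_i$ preserve $\mathcal B$. The distance condition in that lemma is open.

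By Baire's theorem, there is $b_2\in\mathcal B$ with $\|b_2-b_1\|<\delta/(n+1)$ such that, for $i=1,2$,
$$\rho_i\text{ lies in the ideal of }C^*(f,\rho_i,b_2)\text{ generated by }f.\tag{7.1}$$

**Step 3: fullness.** Let $B=C^*(1,a',b_2,f)$. We claim that $\overline{\operatorname{span}}\,BfA=A$.

Otherwise this is a proper closed right ideal. Then there is an irreducible representation of $A$ on a space $\mathcal H$ in which $K=(Bf\mathcal H)^\perp$ is nonzero. The subspace $K$ is $B$-invariant and $fK=0$.

Since $\rho_1\in B$, (7.1) gives $\rho_1K=0$. Hence $K=K_0\oplus K_1$, where $K_0=K\cap\ker a'$ and $\alpha\ge1$ on $K_1$. The element $\rho_2$ is the identity on $K_0$ and zero on $K_1$, so it leaves $K$ invariant. By (7.1) again, $\rho_2K=0$, and thus $K_0=0$.

Now $\alpha\ge1$ on $K$. So $K=\alpha K$, which gives $u^*K=0$. It also gives $u^*(b-\mu)K=0$, because $u,\alpha\in\operatorname{Her}(h)$. For a unit vector $\xi\in K$ we have $b_2\xi\in K$, and therefore
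$$0=u^*b_2\xi=\delta\alpha^2\xi+u^*(b_2-b_1)\xi .$$
The first term on the right has norm at least $\delta$, and the second has norm less than $\delta$. This contradiction proves the claim.

It follows that $A=\overline{\operatorname{span}}\,B(fAf)B$.

**Step 4: encoding.** We have $\operatorname{Her}(f)=\operatorname{Her}(c)\otimes e_{11}$, and this algebra is locally $N$-generated. By Step 3, there are self-adjoint $x_2,\dots,x_n\in\operatorname{Her}(c)$ with
$$\operatorname{dist}\bigl(z,\ C^*(1,a',b_2,f,\,x_2\otimes e_{11},\dots,x_n\otimes e_{11})\bigr)<\varepsilon.\tag{7.2}$$
For arbitrarily small $\delta'>0$, put
$$\beta=\sum_{j=2}^nx_j\otimes e_{jj}+\sum_{j<n}c\otimes(e_{j,j+1}+e_{j+1,j}),\qquad b'=b_2+\delta'\beta .$$

Choose continuous real functions $\ell_i$ that vanish on $(-\infty,1]$, with $\ell_i(\lambda_i)=1$ and $\ell_i(\lambda_j)=0$ for $j\neq i$. Then $\ell_i(\alpha)\in H_0\cap C^*(1,a')$. Since $b_2\in\mathcal B$ and $g$ acts as a unit on $\operatorname{Her}(c)$,
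$$\ell_i(\alpha)(b'-\mu)\ell_j(\alpha)=\delta'\,\beta_{ij}\otimes e_{ij}.$$

So $C=C^*(1,a',b')$ contains every block of $\beta$. It therefore contains $\beta$, $b_2$ and $M_n(C^*(c))$. Since $c$ is strictly positive in $\operatorname{Her}(c)$, it also contains each $x_j\otimes e_{11}$. By (7.2), $\operatorname{dist}(z,C)<\varepsilon$.

Finally, $(a',b')$ is flat. The data are $\lambda+\delta(n+1)$, the same $\mu$ and $t$, and the full element $f$. Here we use $f\in H_0$ and $\beta_{11}=0$. ∎

*Proof of Theorem 7.1.* Let $\mathcal X$ be the closure of the set of flat pairs. It is nonempty, and it contains every self-adjoint pair when $A$ is simple. By Lemma 7.3 and Baire's theorem, a generic $(a,b)\in\mathcal X$ satisfies $C^*(1,a,b)=\tilde A$.

For such a pair, $C^*(a,b)$ is an ideal of codimension at most one in $A$. A nowhere scattered algebra has no characters, so $C^*(a+ib)=A$. ∎

*Proof of Corollary C.* (2) A simple purely infinite algebra has real rank zero [Z2], and its hereditary subalgebras have no nonzero bounded quasitraces. Apply Theorem A.

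(3) Such an algebra has stable rank one, and its lower semicontinuous 2-quasitraces are traces. This follows from work of Thiel, Lin and Ng–Robert; see [ELN, Lemma 2.2 and the proof of Corollary 9.3]. Apply Theorem B.

(1) A simple separable $\mathcal Z$-stable algebra is purely infinite or has stable rank one [R2, FLL]. By (2) and Theorem 7.1, it suffices to show that each hereditary subalgebra $D$ is locally $3$-generated.

The algebra $D$ is $\mathcal Z$-stable [ToW], and $\mathcal Z\cong\mathcal Z^{\otimes\infty}$. So we may assume that $D=D_0\otimes\mathcal Z$ and that the given finite set is $\{x_i\otimes1\}$. Let $d\in D_0$ be strictly positive, let $s$ generate $\mathcal Z$ [TW], and let the $h_i\in\mathcal Z_+$ be nonzero and mutually orthogonal.

The elements $d\otimes1$ and $d\otimes s$ generate $C^*(d)\otimes\mathcal Z$. Adjoining $\sum_ix_i\otimes h_i$ gives each $x_i\otimes h_i^2$. By simplicity of $\mathcal Z$, it gives each $x_i\otimes1$. ∎
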